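# Lifespan and stability of small oscillons of the electroweak equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the classical electroweak equations in $\mathbb R^{1+3}$ when the Higgs mass is twice the $W$ mass. Simulations by Farhi, Graham, Khemani, Markov and Rosales, and by Graham, indicate that at this mass ratio there are stable oscillons, that is, localized oscillating solutions with an extremely long life. We prove this at small amplitude, for a range of mixing angles containing zero and the physical value. For each $0<\varepsilon\ll1$ we construct a solution of amplitude $\varepsilon^2$ and width $\varepsilon^{-1}$ which is time periodic, up to an exponentially small error, until time $e^{c/\varepsilon}$. An arbitrary perturbation of size $d$ remains of size at most $(T_*/\varepsilon)^\kappa d$ until time $T_*$, provided $T_*\le e^{c/\varepsilon}$ and $d\le(\varepsilon/T_*)^{2\kappa}$. No symmetry is assumed, and the massless photon is included.

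**Keywords:** electroweak equations; oscillons; nonrelativistic regime; long time stability.

## 1 Introduction

### 1.1 Setting

The bosonic sector of the electroweak theory is a Yang–Mills–Higgs system with group $SU(2)\times U(1)$. We normalize the $W$ mass to $1$ and use the unitary gauge, which is available where the Higgs doublet does not vanish. The unknown is $U=(h,W^1,W^2,Z,A)$. Here $1+h$ is the modulus of the Higgs field divided by its vacuum value, and the other entries are real one-forms on $\mathbb R^{1+3}$. In signature $(-,+,+,+)$ the Lagrangian is
$$
\mathcal L=-\tfrac14\sum_{a=1}^3F^a_{\mu\nu}F^{a\mu\nu}-\tfrac14G_{\mu\nu}G^{\mu\nu}-\tfrac12\rho\,(W^1\!\cdot W^1+W^2\!\cdot W^2+M^2Z\cdot Z)-2\,\partial h\cdot\partial h-2(\rho-1)^2, \tag{1.1}
$$
where
$$
\rho=(1+h)^2,\qquad F^a_{\mu\nu}=\partial_\mu W^a_\nu-\partial_\nu W^a_\mu+\epsilon_{abc}W^b_\mu W^c_\nu,\qquad W^3=sA+M^{-1}Z,\qquad G=d(M^{-1}A-sZ).
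$$
The parameters are $s=\sin\theta_W$ and the $Z$ mass $M=1/\cos\theta_W$. The Higgs mass in (1.1) is $2$. We assume
$$
1\le M<\tfrac32. \tag{1.2}
$$
The measured value is $M\approx1.13$. For $M=1$ the photon $A$ decouples and (1.1) is the $SU(2)$ gauged Higgs model.

We put the photon in the Coulomb gauge $\partial_jA_j=0$. The Cauchy data are then
$$
X=(q,v),\qquad q=(h,W^1_j,W^2_j,Z_j,A_j),\qquad v=\partial_tq,
$$
and the time components are determined by the Gauss laws. Let $\mathcal X$ be the space of such data with $(h,v^h)\in H^4\times H^3$ and the other components in $H^3\times H^2$. Let $\dot{\mathcal X}$ be the larger space in which $A_j\in H^3$ is replaced by $A_j\in L^6$, $\nabla A_j\in H^2$.

Farhi, Graham, Khemani, Markov and Rosales [6] found numerically an oscillon of the $SU(2)$ model in the spherical ansatz, and saw it only at the mass ratio $2:1$. Graham [9, 10] simulated the full equations without symmetry. He observed that the oscillon persists, although it is coupled to a massless field and no conserved charge protects it. A formal small amplitude expansion in a reduced spherical ansatz leads to a quadratic Schrödinger system; see Sfakianakis [18], who notes that his analysis does not cover perturbations outside the ansatz. For recent numerical work see [5].

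Rigorous results on exponentially long-lived oscillons have concerned scalar equations, mainly in one space dimension. Following the asymptotic analysis of Segur and Kruskal [17], pulses with exponentially small tails were constructed by spatial dynamics in [12, 16, 8]. This method gives long-lived solutions but does not address their stability. Floquet modes of one-dimensional oscillons are computed perturbatively in [2]. In the opposite direction, data that are small in weighted norms disperse in the $U(1)$ Higgs model [4]. We know of no earlier proof that the electroweak equations have long-lived oscillons, stable or not. We give one here for small amplitudes.

Constants $C,c>0$ may depend on $M$ but not on $\varepsilon$, and $o(1)$ refers to $\varepsilon\to0$. The letter $\gamma$ stands for a quantity $Ce^{-c/\varepsilon}$ and may be enlarged from line to line. Thus $\varepsilon^{-C}\gamma$ and positive powers of $\gamma$ are again written $\gamma$. We write $V^i$, $i\in\{1,2,Z\}$, for $W^1,W^2,Z$, and $m_i$ for their masses $1,1,M$. The *massive fields* are $h$ and the $V^i$. We let $\mathbf W$ collect the vector fields of mass one: $\mathbf W=(W^1,W^2)$ if $M>1$, and $\mathbf W=(W^1,W^2,Z)$ if $M=1$. Finally $\Box=\Delta-\partial_t^2$, and $\mathbf P$ is the projection on divergence-free fields.

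### 1.2 Main results

The shape of the oscillon is governed by
$$
-\Delta Q+Q=RQ,\qquad -\Delta R+4R=Q^2\qquad\text{in }\mathbb R^3. \tag{1.3}
$$
A *ground state* is a positive $H^1$ solution that minimizes $\int(2|\nabla Q|^2+|\nabla R|^2-2RQ^2)$ at fixed $\int(2Q^2+4R^2)$. Ground states exist; see [13] and Lemma 3.2. Given a ground state, a real unit vector $\mathbf n$ and a frequency $\omega$, let $U^0$ be the field with
$$
h^0=-\varepsilon^2R(\varepsilon x)\cos2\omega t,\qquad (\mathbf W^0_j)_{j=1,2,3}=\sqrt8\,\varepsilon^2Q(\varepsilon x)\,\mathbf n\cos\omega t, \tag{1.4}
$$
and all other components zero. Let $X^0(t)$ be its Cauchy data. A free wave of this shape disperses on the time scale $\varepsilon^{-2}$.

**Theorem 1.1.** *Assume (1.2). There is $c>0$ such that for all small $\varepsilon>0$ the Euler–Lagrange equations of (1.1) have a solution $U_\varepsilon$ on $|t|\le e^{c/\varepsilon}$ with the following properties.*

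*(i) There are a ground state, a unit vector $\mathbf n$ and a frequency $\omega$ with $1-\omega^2=\varepsilon^2(1+o(1))$, all depending on $\varepsilon$, such that uniformly for $|t|\le e^{c/\varepsilon}$,*
$$
\|U_\varepsilon(t)-U^0(t)\|_{L^\infty}=o(\varepsilon^2),\qquad \|X_\varepsilon(t)-X^0(t)\|_{\dot{\mathcal X}}=o(\varepsilon^{1/2}). \tag{1.5}
$$

*(ii) On this interval, $X_\varepsilon(t)$ stays within $e^{-c/\varepsilon}$ in $\mathcal X$ of a $2\pi/\omega$-periodic function of $t$.*

Since $\|X^0(t)\|_{\dot{\mathcal X}}\sim\varepsilon^{1/2}$, almost all the energy stays in a region of radius $O(\varepsilon^{-1})$ during the whole interval. The second theorem is the stability statement.

**Theorem 1.2.** *There are $c,\kappa>0$ such that the following holds for small $\varepsilon$. Let $1\le T_*\le e^{c/\varepsilon}$, and let $X(0)\in X_\varepsilon(0)+\mathcal X$ satisfy*
$$
d:=\|X(0)-X_\varepsilon(0)\|_{\mathcal X}\le(\varepsilon/T_*)^{2\kappa}.
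$$
*Then the solution with data $X(0)$ exists on $[-T_*,T_*]$, and*
$$
\sup_{|t|\le T_*}\|X(t)-X_\varepsilon(t)\|_{\mathcal X}\le(T_*/\varepsilon)^\kappa\,d. \tag{1.6}
$$

The perturbation may be charged and need not be localized. In particular, an open set of data produces oscillons with exponentially long lifespan.

**Remark 1.3.** The allowed size of the perturbation decreases like a power of $T_*$. We do not prove stability over exponentially long times for perturbations of fixed relative size, and we give no upper bound on the lifespan. Our oscillons are selected by a variational principle. We do not determine $\mathbf n$, and we make no claim about the particular finite amplitude solutions computed in [6, 9].

### 1.3 Main ideas

We construct a periodic approximate solution with an exponentially small residual, and show that the linearized flow around it grows at most polynomially. There are three ingredients.

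The first is the choice of the approximate solution. At leading order every polarization $\mathbf n$ has the same energy. This degeneracy is not a symmetry of (1.1), so a wrong choice could lead to a slow instability. We take an almost minimizer of an averaged action, in the spirit of Whitham [20] and of the variational theory of standing waves [11]. Its reduced Hessian is nonnegative up to an exponentially small error. We therefore need neither the higher order terms that select $\mathbf n$, nor uniqueness or nondegeneracy of ground states.

The second is an estimate for low spatial frequencies. In the Floquet picture [14], the linearized equation is a quadratic pencil $P_0+\sigma P_1-\sigma^2P_2$ with Hermitian coefficients. After a Schur complement reduction, the sign of the Hessian and the positivity of $P_2$ exclude growing modes.

The third concerns the other frequencies, where the pencil has no sign and parametric resonances occur. Such waves leave the oscillon in time $O(\varepsilon^{-1})$, while their coupling to it is $O(\varepsilon^2)$. Weighted resolvent estimates make them perturbative. An annulus of nonresonant frequencies separates the two regimes, and a Combes–Thomas argument [3] shows that the coupling across it is exponentially small.

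Section 2 gives two equivalent forms of the equations and states the results on approximate solutions. These solutions are constructed in Section 3 and estimated in Section 4. Their linear stability is proved in Section 5, and Theorems 1.1 and 1.2 are deduced in Section 6.

## 2 Reformulation of the equations

### 2.1 The equivalent Lagrangian system

The time components $b=(W^1_0,W^2_0,Z_0,A_0)$ enter (1.1) without time derivatives. Put
$$
\tilde v=(v^1,v^2,v^Z,v^A,0,0,0),\qquad \mathsf Db=(\nabla W^1_0,\nabla W^2_0,\nabla Z_0,\nabla A_0,W^1_0,W^2_0,MZ_0).
$$
Give $\mathcal B=H^1\times H^1\times H^1\times\dot H^1$ the norm $\|\mathsf Db\|_{L^2}$. Then
$$
\int\mathcal L\,dx=2\|v^h\|_{L^2}^2+\tfrac12\|\tilde v-\mathsf Db-\Gamma(q)b\|_{L^2}^2-\mathsf V(q),
$$
$$
\mathsf V(q)=\int\Big(\tfrac14\sum_{a,j,l}(F^a_{jl})^2+\tfrac14\sum_{j,l}G_{jl}^2+\tfrac12\rho\sum_{i,j}m_i^2(V^i_j)^2+2|\nabla h|^2+2(\rho-1)^2\Big)dx .
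$$
The expression $\Gamma(q)b$ is a pointwise bilinear product. We split $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_1$ acts on the $V_0^i$ and $\Gamma_2(q)A_0=sA_0(W^2,-W^1,0,\dots,0)$. As operators from $\mathcal B$ to $L^2$,
$$
\|\Gamma_1(q)\|\lesssim\|q\|_{L^\infty},\qquad\|\Gamma_2(q)\|\lesssim\|(W^1,W^2)\|_{L^3}. \tag{2.1}
$$

For small $q$, the Gauss laws say that $b=b(q,v)$ is the minimizer in
$$
\mathsf T(q,v)=2\|v^h\|_{L^2}^2+\tfrac12\min_{b\in\mathcal B}\|\tilde v-\mathsf D_qb\|_{L^2}^2,\qquad \mathsf D_q=\mathsf D+\Gamma(q). \tag{2.2}
$$
We write $\mathfrak e=\tilde v-\mathsf D_qb$ at the minimum. The Lagrange equations of $\mathsf T-\mathsf V$ are the remaining field equations, with $\mathbf P$ applied to the photon equation. The kinetic energy $\mathsf T$ is quadratic in $v$ and is a convergent power series in $q$.

### 2.2 The equivalent semilinear system

Let $K^a_\nu=\partial^\mu F^a_{\mu\nu}+\epsilon_{abc}W^{b\mu}F^c_{\mu\nu}$. The Euler–Lagrange expressions of (1.1) are
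$$
\begin{aligned}
E^h&=\Box h-2(1+h)(\rho-1)-\tfrac14(1+h)\textstyle\sum_i m_i^2V^i\cdot V^i,\qquad E^a=K^a-\rho W^a\quad(a=1,2),\\
E^Z_\nu&=M^{-1}K^3_\nu-s\,\partial^\mu G_{\mu\nu}-M^2\rho Z_\nu,\\
E^A_\nu&=sK^3_\nu+M^{-1}\partial^\mu G_{\mu\nu}=:\Box A_\nu-\partial_\nu(\partial\cdot A)-J_\nu .
\end{aligned}
$$
With $B=W^3-MZ$, define
$$
\mathfrak c^1=\rho^{-1}\partial\cdot(\rho W^1)-B\cdot W^2,\qquad\mathfrak c^2=\rho^{-1}\partial\cdot(\rho W^2)+B\cdot W^1,\qquad\mathfrak c^Z=\rho^{-1}\partial\cdot(\rho Z).
$$
Insert $K^a=E^a+\rho W^a$ and $K^3=sE^A+M^{-1}E^Z+M\rho Z$ in the identity $\partial\cdot K^a+\epsilon_{abc}W^b\cdot K^c=0$. This gives
$$
m_i^2\rho\,\mathfrak c^i=-\partial\cdot E^i+(\text{bilinear in }U\text{ and }E),\qquad\partial\cdot E^A=s(W^2\cdot E^1-W^1\cdot E^2). \tag{2.3}
$$

As is usual for Proca fields (compare [4]), we consider the equations $E^h=0$, $E^i_\nu+\partial_\nu\mathfrak c^i=0$, $E^A_j=0$. We eliminate $\partial_t^2h$ from the second of these by means of the first. In the Coulomb gauge we obtain
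$$
(\Box-4)h=N^h,\qquad(\Box-m_i^2)V^i_\nu=N^i_\nu,\qquad\Box A_j=(\mathbf PJ)_j,\qquad\partial_tA_0=\Delta^{-1}\operatorname{div}J. \tag{2.4}
$$
Here $N^h$ is a polynomial in the undifferentiated massive fields, $N^i$ is an analytic function of $(U,\partial U,\nabla\partial h)$, and $J$ is a polynomial in $(U,\partial U)$. The last Gauss law reads $\Delta A_0=J_0$.

The energy space $\mathcal Z$ for (2.4) is defined by
$$
(h,\partial_th)\in H^4\times H^3,\qquad(V^i,\partial_tV^i)\in H^3\times H^2,\qquad A_\nu\in L^6,\qquad\nabla A_\nu,\ \partial_tA_j\in H^2 .
$$

**Proposition 2.1.** *For $X$ in a small ball of $\dot{\mathcal X}$, the field equations have a unique solution in $C([-20,20];\mathcal Z)$. It depends analytically on $X$, with uniformly bounded derivatives. The same holds for the map $Y\mapsto X^{X+Y}(t)-X^X(t)$ on a small ball of $\mathcal X$, where $X^X(t)$ is the solution with data $X$.*

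*Proof.* The Gauss laws are a small perturbation of $(m_i^2-\Delta)V^i_0=-\operatorname{div}v^i$, $\Delta A_0=0$. The terms added to the last equation lie in $L^1\cap H^2$. Hence they determine $V_0^i\in H^3$ and $\nabla A_0\in H^2$ analytically. We define $\partial_tV^i_0(0)$ by $\mathfrak c^i(0)=0$.

The right sides of (2.4) are analytic on a ball of $\mathcal Z$. They take values in $H^3$, $H^2$, $H^2$ and $\{\nabla f\in H^2\}$ respectively, and they vanish to second order. Picard iteration therefore solves (2.4).

For this solution $E^i=-\partial\mathfrak c^i$. So (2.3) is a linear homogeneous system made of wave equations for the $\mathfrak c^i$ and an ordinary differential equation for $E_0^A$. Its data vanish, and thus all field equations hold. The last assertion follows from $A_j(t)=A_j(0)+\int_0^tv^A_j$. ∎

### 2.3 Approximate solutions and stability

Write $T=2\pi/\omega$, and denote the average over a period by a bar.

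**Theorem 2.2.** *For small $\varepsilon$ there are $\omega$ and a smooth $T$-periodic field $U_a$, with $q_a$ even in $t$ and $b_a=b(q_a,\partial_tq_a)$, such that:*

*(i) $1-\omega^2=\varepsilon^2(1+o(1))$, and $U_a$ satisfies (1.5) for all $t$;*

*(ii) all Euler–Lagrange expressions of $U_a$ are $O(\gamma)$ in every $H^n$, and $U_a$ solves (2.4) with errors $O(\gamma)$ in the spaces used above;*

*(iii) for every space-time multi-index $\alpha$,*
$$
|\partial^\alpha U_a|\lesssim\varepsilon^2\langle\varepsilon x\rangle^{-2}+\gamma,\qquad|\partial^\alpha\overline{h_a}|\lesssim\varepsilon^4\langle\varepsilon x\rangle^{-2}+\gamma. \tag{2.5}
$$

Let $U^*$ be the exact solution with data $X_a=X_a(0)$. By (ii) and the Lipschitz estimate for (2.4), $U^*-U_a=O(\gamma)$ in $C([-20,20];\mathcal Z)$. Hence the time $T$ map $\Phi$ satisfies, for small $Y\in\mathcal X$,
$$
\Phi(X_a+Y)=X_a+\mathsf SY+O(\gamma+\|Y\|_{\mathcal X}^2)\quad\text{in }\mathcal X,\qquad\mathsf S:=\Phi'(X_a). \tag{2.6}
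$$

**Theorem 2.3.** *For the field $U_a$ constructed in Section 3, the spectrum of $\mathsf S$ lies in $|\lambda|\le1+e^{-c/\varepsilon}$. Moreover $\|\mathsf S^n\|_{\mathcal X\to\mathcal X}\le(n/\varepsilon)^C$ for $1\le n\le e^{c/\varepsilon}$.*

### 2.4 Some structural observations

**(1) The nonlinear terms.** Every term of $N^h$ and $N^i$ contains a massive factor. Every term of $J$ contains two factors from $W^1,W^2$ and their derivatives. In $N^Z$, each quadratic term containing $Z$ is a product with $h$ or a derivative of $h$.

**(2) Resonant channels.** The quadratic parts of $\mathsf T$ and $\mathsf V$ are $\frac12\langle\mu v,v\rangle$ and $\frac12\langle\mu(m^2-\Delta)q,q\rangle$, where $m$ is the mass of the field. The multiplier $\mu$ equals $4$ on $h$, equals $1$ on transverse fields, and equals $m^2/(m^2+|\xi|^2)$ on longitudinal massive fields.

A *channel* is a field together with a time harmonic $k\in\mathbb Z$. The *resonant* channels are $(\mathbf W,\pm1)$, $(h,\pm2)$ and $(A,0)$. By (1.2) we can fix $\delta>0$ so small that, with $\sigma_0=\delta^2/200$, for $|\sigma|\le\sigma_0$ and $\omega$ near $1$,
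$$
\begin{aligned}
|m^2+|\xi|^2-(\sigma+k\omega)^2|&\gtrsim\langle k\rangle^2&&\text{in nonresonant channels, for }|\xi|\le2\delta,\\
|m^2-(\sigma+k\omega)^2|&\le\delta^2/32&&\text{in resonant channels.}
\end{aligned}\tag{2.7}
$$
Let $\Pi$ be the projection on $|\xi|\le\delta$. Let $\chi(\xi)$ be a smooth cutoff equal to $1$ on $|\xi|\le\delta$ and supported in $|\xi|\le2\delta$.

**(3) Majorants.** The terms in the expansions of $\mathsf T$, $\mathsf V$ and $b$ are built from products and Fourier multipliers. We shall estimate them by Hölder and Sobolev inequalities, starting from norms that depend only on the moduli of Fourier coefficients. These estimates persist if every Fourier transform and every symbol is replaced by its modulus. By the triangle inequality they therefore persist with exponential Fourier weights whose exponent is subadditive.

## 3 Averaged action and approximate solutions

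### 3.1 Expansion of the action

Consider real $2\pi$-periodic functions $q(\theta,x)$ with $q=\Pi q$ and divergence-free $A$. Write $q=p+r$, where $p$ is the part in the resonant channels. We parametrize $p$ and $r$ by
$$
\mathbf W=\varepsilon^2\mu^{-1/2}\operatorname{Re}\big(\psi(\varepsilon x)e^{-i\theta}\big),\qquad h=\varepsilon^2\operatorname{Re}\big(\varphi(\varepsilon x)e^{-2i\theta}\big),\qquad A=\varepsilon^2a(\varepsilon x),\qquad r=\varepsilon^{3/2}\tilde r .
$$
We use the norm $\|q\|_*^2=\|(\psi,\varphi)\|_{H^1}^2+\|\nabla a\|_{L^2}^2+\|\tilde r\|_{H^1_\theta L^2_x}^2$.

On bounded sets, the Sobolev and Bernstein inequalities give, uniformly in $\theta$,
$$
\|q^{\rm mass}\|_{L^2}\lesssim\varepsilon^{1/2},\qquad\|q^{\rm mass}\|_{L^3}\lesssim\varepsilon,\qquad\|\nabla q\|_{L^2}+\|q\|_{L^\infty}+\|r\|_{L^2\cap L^\infty}\lesssim\varepsilon^{3/2}. \tag{3.1}
$$
The same bounds hold for $\partial_\theta q$ in $L^2_\theta$, and also $\|\partial_\theta q\|_{L^2_{\theta,x}}\lesssim\varepsilon^{1/2}$. Removing the factor $\mu^{-1/2}=1+O(|\xi|)$ changes $\mathbf W$ by a term obeying the bounds for $r$.

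Let $\mathcal V(q)$ and $\mathcal T(q)$ be the $\theta$-averages of $\mathsf V(q)$ and $\mathsf T(q,\partial_\theta q)$. The averaged action of $q(\omega t,x)$ is $-\mathcal A_\omega$, where $\mathcal A_\omega=\mathcal V-\omega^2\mathcal T$. Define
$$
H=\tfrac14\|\nabla\psi\|^2_{L^2}+\|\nabla\varphi\|^2_{L^2}+\tfrac14\operatorname{Re}\int\bar\varphi\,\psi\cdot\psi,\qquad\mathcal N=\tfrac14\|\psi\|^2_{L^2}+4\|\varphi\|^2_{L^2},
$$
$$
\mathcal C=\tfrac{s^2}2\|\operatorname{Im}(\bar\psi^1\cdot\psi^2)\|^2_{\dot H^{-1}} .
$$
Let $\mathcal Q$ be the quadratic part of $\mathcal V-\mathcal T$ on the nonresonant channels. By (2.7) it is uniformly nondegenerate on $H^1_\theta L^2_x$.

**Lemma 3.1.** *On bounded sets of $\|\cdot\|_*$, and with any fixed number of derivatives,*
$$
\varepsilon^{-3}(\mathcal V-\mathcal T)=H+\mathcal C+\tfrac12\|\nabla a\|_{L^2}^2+\mathcal Q(\tilde r)+O(\varepsilon^{1/2}),\qquad\varepsilon^{-1}\mathcal T=\mathcal N+O(\varepsilon^2).
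$$

*Proof.* The quadratic terms are computed from observation (2).

The cubic terms of $\mathsf V$ containing a derivative have an undifferentiated massive factor. By (3.1) they are $O(\varepsilon^{3/2}\varepsilon^{3/2}\varepsilon^{1/2})$. The quartic terms have two massive factors and are $O(\varepsilon^4)$. The remaining cubic terms are
$$
\int\Big(h\sum_{i,j}m_i^2(V^i_j)^2+8h^3\Big). \tag{3.2}
$$
A factor $r$ makes such a term $O(\varepsilon^{7/2})$. On $p$, the average of (3.2) is $\varepsilon^3$ times the cubic term of $H$, up to $O(\varepsilon^{7/2})$.

For $\mathsf T$, let $b_0=\mathsf D^*\tilde v$ be the minimizer at $q=0$. It has no $A_0$ component, and $\|b_0\|_{\mathcal B}\lesssim\|\nabla v\|_{L^2}\lesssim\varepsilon^{3/2}$. Put $\mathfrak e_0=\tilde v-\mathsf Db_0$ and $\mathfrak e_1=\mathfrak e_0-\Gamma b_0$. The minimum in (2.2) equals
$$
\|\mathfrak e_1\|^2-\big\langle(\mathsf D_q^*\mathsf D_q)^{-1}\mathsf D_q^*\mathfrak e_1,\mathsf D_q^*\mathfrak e_1\big\rangle .
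$$
Since $\mathsf D^*\mathfrak e_0=0$, (2.1) and (3.1) give
$$
\Gamma b_0=O(\varepsilon^3),\qquad\mathsf D_q^*\mathsf D_q=1+O(\varepsilon),\qquad\mathsf D_q^*\mathfrak e_1=\Gamma_2^*\tilde v+O(\varepsilon^2),\qquad\Gamma_2^*\tilde v=O(\varepsilon^{3/2}).
$$
So the average of the minimum is that of $\|\mathfrak e_0\|^2-\|\Gamma_2^*\tilde v\|^2$, up to $O(\varepsilon^{7/2})$.

Here $\Gamma_2^*\tilde v$ is identified with $s(W^2\cdot v^1-W^1\cdot v^2)\in\dot H^{-1}$. Up to $O(\varepsilon^2)$, this equals $s\varepsilon^4\operatorname{Im}(\bar\psi^2\cdot\psi^1)(\varepsilon x)$, which yields $\mathcal C$.

All these bounds are bounds on the terms of convergent power series. They hold on complex balls, and Cauchy's inequalities control the derivatives. ∎

### 3.2 The limit problem

The Gagliardo–Nirenberg inequality and the scaling $(\psi,\varphi)\mapsto\ell^2(\psi,\varphi)(\ell\,\cdot)$ give, on real functions,
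$$
\inf\{H:\mathcal N=n\}=-\kappa_0n^3,\qquad0<\kappa_0<\infty .
$$
Put $n_*=(3\kappa_0)^{-1/2}$, $\beta=1/(4n_*^3)$ and $F_*=H+\beta\mathcal N^4$. The function $-\kappa_0n^3+\beta n^4$ has its minimum at $n_*$, and $4\beta n_*^3=1$.

**Lemma 3.2.** *On real functions, minimizing sequences of $F_*$ are precompact in $H^1$ modulo translations. Every minimizer has the form $(\psi_*,\varphi_*)=(\sqrt8Q\mathbf n,-R)$ with $(Q,R)$ a ground state. At a minimizer, the Hessian of $F_*$ in imaginary directions is coercive on the orthogonal complement of $i(\psi_*,2\varphi_*)$.*

*Proof.* We use concentration compactness [15]. A minimizing sequence is bounded. Since $\inf F_*<0$, it does not tend to zero in $L^3$. After translation, a subsequence has a weak limit with $\mathcal N=n_1>0$. Let $n_2$ be the limit of $\mathcal N$ on the remainder. Both $H$ and $\mathcal N$ split asymptotically, so
$$
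\inf F_*\ge-\kappa_0(n_1^3+n_2^3)+\beta(n_1+n_2)^4 .
$$
This forces $n_2=0$. Convergence follows in $L^2$, then in $L^3$, and then in $H^1$.

Replacing a minimizer by $(|\psi|\mathbf n,-|\varphi|)$ does not increase $F_*$. Write the new minimizer as $(\sqrt8Q\mathbf n,-R)$. Its Euler–Lagrange equations are (1.3), so $Q,R$ are smooth and positive. The case of equality shows that $\psi/|\psi|$ is constant and $\varphi<0$.

In an imaginary direction $i(y,y')$ the first variation of $\mathcal N$ vanishes. Write $y=\sqrt8Q\alpha_1\mathbf n+y^\perp$ and $y'=-R\alpha_2$. By (1.3), half the Hessian equals
$$
\tfrac14\int\big(|\nabla y^\perp|^2+(1+R)|y^\perp|^2\big)+\int\big(2Q^2|\nabla\alpha_1|^2+R^2|\nabla\alpha_2|^2+RQ^2(2\alpha_1-\alpha_2)^2\big).
$$
This is nonnegative, with kernel $i\mathbb R(\psi_*,2\varphi_*)$. The form is a compact perturbation of a coercive one, and the last assertion follows. ∎

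### 3.3 Choice of the approximate solution

Define $\mathcal F=\mathcal V-\mathcal T+\beta\varepsilon^{-1}\mathcal T^4$. At a given $q$, set $\omega^2=1-4\beta\varepsilon^{-1}\mathcal T(q)^3$. Then
$$
\mathcal F'=\mathcal A_\omega',\qquad\mathcal F''=\mathcal A_\omega''+12\beta\varepsilon^{-1}\mathcal T^2\,\mathcal T'\otimes\mathcal T'. \tag{3.3}
$$

**Proposition 3.3.** *There is $q$, even in $\theta$, with the following properties.*

*(i) $\|(\psi,\varphi)-(\psi_*,\varphi_*)\|_{H^1}+\|\nabla a\|_{L^2}+\|\tilde r\|_{H^1_\theta L^2_x}=o(1)$ for some minimizer of $F_*$. In particular $1-\omega^2=\varepsilon^2(1+o(1))$.*

*(ii) $\mathcal A'_\omega(q)$ vanishes on the nonresonant channels and is $O(e^{-1/(2\varepsilon)})$ on the resonant ones, when tested against functions with $|\xi|\le\delta$.*

*(iii) For every $u=\Pi u\in H^1_\theta L^2_x$, even or not,*
$$
\mathcal F''(q)(u,u)\ge-\gamma\|u\|^2-C\|(\mathcal F''(q)u)_r\|^2. \tag{3.4}
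$$
*Here the norms are those of $H^1_\theta L^2_x$ and of its dual, and $(\cdot)_r$ is the nonresonant part.*

*Proof.* Fix a ball of $p$'s containing all minimizers of $F_*$ well inside it. By Lemma 3.1 and the nondegeneracy of $\mathcal Q$, the equation $\partial_r\mathcal F=0$ has a unique small solution $\tilde r(p)=O(\varepsilon^{1/2})$. The reduced functional is
$$
\mathcal F_{\rm red}(p)=\varepsilon^{-3}\mathcal F(p+r(p))=F_*+\mathcal C+\tfrac12\|\nabla a\|_{L^2}^2+O(\varepsilon^{1/2})\quad\text{in }C^3 .
$$
It is invariant under shifts of $\theta$. It is also invariant under $\theta\mapsto-\theta$, which conjugates $(\psi,\varphi)$.

Among real $p$ in the ball, choose one at which $\mathcal F_{\rm red}$ is within $e^{-1/\varepsilon}$ of its infimum. On real functions $\mathcal C=0$. Also, the frequency restriction on $(\psi,\varphi)$ disappears as $\varepsilon\to0$. So Lemma 3.2 gives (i) after a translation, and $p$ lies well inside the ball.

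By Taylor's formula and the $C^3$ bound, in real directions the gradient is $O(e^{-1/(2\varepsilon)})$ and the Hessian is at least $-Ce^{-1/(3\varepsilon)}$. By the reflection symmetry, the gradient vanishes in imaginary directions and the Hessian has no mixed terms. This proves (ii).

In imaginary directions $\mathcal C''\ge0$. By Lemma 3.2 and the compactness of the set of minimizers modulo translations, $\mathcal F''_{\rm red}$ is uniformly coercive on the complement of $i(\psi_*,2\varphi_*)$. The generator $z=i(\psi,2\varphi)$ of shifts in $\theta$ is uniformly transversal to this complement. Differentiating the shift invariance and using (ii) gives $\mathcal F''_{\rm red}z=O(\gamma)$. Therefore $\mathcal F''_{\rm red}\ge-\gamma$ in all directions.

Finally $\varepsilon^3\mathcal F''_{\rm red}$ is the Schur complement of $\mathcal F''_{rr}$. If $p_u$ is the resonant part of $u$, then
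$$
\mathcal F''(u,u)=\varepsilon^3\mathcal F''_{\rm red}(p_u,p_u)+\big\langle(\mathcal F''_{rr})^{-1}(\mathcal F''u)_r,(\mathcal F''u)_r\big\rangle .
$$
Since $\mathcal F''_{rr}$ has a uniformly bounded inverse, (3.4) follows. ∎

We set $q_a(t,x)=q(\omega t,x)$ and $b_a=b(q_a,\partial_tq_a)$. This defines $U_a$.

## 4 Regularity of approximate solutions

### 4.1 Decay in frequency

For $\nu\ge0$ let $\Lambda_\nu$ be the Fourier multiplier $e^{\nu(|k|+|\xi|/\varepsilon)}$.

**Lemma 4.1.** *There is $\nu>0$, independent of $\varepsilon$, such that $\|\Lambda_\nu q\|_*\lesssim1$. In this weighted norm the components $a$ and $\tilde r$ are $O(\varepsilon^{1/2})$.*

*Proof.* Split $\mathcal A_\omega=\mathcal A^0+\mathcal A^1+\mathcal A^2$. Here $\mathcal A^0$ is the quadratic part, and $\mathcal A^1$ is the average of (3.2) plus that of $\frac{\omega^2}2\|\Gamma_2^*\tilde v\|^2$. By the proof of Lemma 3.1, $\mathcal A^2=O(\varepsilon^{7/2})$.

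The form $\varepsilon^{-3}\mathcal A^0$ is diagonal in $(k,\xi)$. It is uniformly nondegenerate for $\|\cdot\|_*$, because $1-\omega^2\sim\varepsilon^2$. The term $\mathcal A^1$ does not involve the photon. We have $\|q^{\rm mass}\|_{L^4}^2\lesssim\varepsilon^{5/2}$, and the Coulomb potential $\Gamma_2^*\tilde v$ is $O(\varepsilon^{3/2})$ in $L^2_\theta L^6_x$. Hence
$$
|(\mathcal A^1)'(q)u|\lesssim\varepsilon^{5/2}\|u^{\rm mass}\|_{H^1_\theta L^2_x}.
$$

Let $\|q\|_*\le C_1$, and suppose $\|\Lambda_\nu q\|_*\le3C_1$ for some small $\nu$. By observation (3), the preceding estimates hold with the weight $\Lambda_\nu$. We invert $\mathcal A^0$ in Proposition 3.3(ii). The weighted norms of $a$ and $\tilde r$ are then $O(\varepsilon^{1/2})$. That of the massive resonant part with $|\xi|\ge L\varepsilon$ is $O(L^{-1}+\varepsilon^{1/2})$. The remaining part has weighted norm at most $e^{\nu(2+L)}C_1$.

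Choose $L$ large and then $\nu$ small. We obtain $\|\Lambda_\nu q\|_*\le2C_1$, and continuity in $\nu$ closes the argument. To ensure that the norms are finite, one first replaces $|k|$ by $\min(|k|,n)$ and then lets $n\to\infty$. ∎

We now reduce $\nu$ by a fixed factor. We have
$$
b_a=(\mathsf D_q^*\mathsf D_q)^{-1}\mathsf D_q^*\tilde v=\mathsf D^*\tilde v+\Gamma^*\tilde v+O(\varepsilon^{5/2}),
$$
and $\operatorname{Im}(\bar\psi^2\cdot\psi^1)=0$ because $\psi$ is real. So, with the weight $\Lambda_\nu$ and uniformly in $t$,
$$
\|b_a\|_{\mathcal B}\lesssim\varepsilon^{3/2},\qquad\|\nabla A_{a,0}\|_{L^2}\lesssim\varepsilon^2,\qquad\|\mathfrak e\|_{L^2}\lesssim\varepsilon^{1/2}.
$$
By Bernstein's inequality, the weighted majorants of $U_a$, $\mathfrak e$ and their derivatives satisfy
$$
\|\partial^\alpha U_a\|_{L^\infty}+\|\mathfrak e\|_{L^\infty}\lesssim\varepsilon^2,\qquad\|\partial^\alpha U_a^{\rm mass}\|_{L^3}+\|\mathfrak e\|_{L^3}\lesssim\varepsilon. \tag{4.1}
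$$
The time components, the photon and $r$ are $o(\varepsilon^2)$ in $L^\infty$. Interpolating Proposition 3.3(i) with Lemma 4.1, we find
$$
\|\partial^\alpha(U_a-U^0)\|_{L^\infty}=o(\varepsilon^2)\quad\text{for all }\alpha,\qquad\|X_a(t)-X^0(t)\|_{\dot{\mathcal X}}=o(\varepsilon^{1/2}). \tag{4.2}
$$

Next we estimate the residual. The Gauss laws hold exactly. The residual of the Lagrange equations is $O(\gamma)$ for $|\xi|\le\delta$ by Proposition 3.3(ii). For $|\xi|>\delta$ it consists of nonlinear terms, whose $\Lambda_\nu$-weighted norms are polynomially bounded in $1/\varepsilon$. It is therefore $O(\gamma)$ in every $H^n$.

By (2.3), $\operatorname{div}E^A=O(\gamma)$ in $L^1\cap H^n$. Hence the longitudinal part of $E^A$ is $O(\gamma)$ in $H^n$, and then so are the $\mathfrak c^i$. Thus $U_a$ solves (2.4) up to $O(\gamma)$. We also record that
$$
\partial\cdot J=O(\gamma),\qquad\mathbf P\overline{E^A}=O(\gamma)\ \text{ in }\dot H^{-1}\cap H^n. \tag{4.3}
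$$

### 4.2 Decay in space

**Lemma 4.2.** *The massive fields satisfy $|\partial^\alpha U_a^{\rm mass}|\lesssim\varepsilon^2\langle\varepsilon x\rangle^{-4}+\gamma$, and (2.5) holds.*

*Proof.* **Massive fields.** We have $U_a=\chi(D)U_a+O(\gamma)$. By (2.4), each harmonic of a massive field equals, up to $O(\gamma)$, the multiplier $\chi(\xi)/(k^2\omega^2-m^2-|\xi|^2)$ applied to the same harmonic of its nonlinearity.

In a nonresonant channel the kernel is a Schwartz function of size $\langle k\rangle^{-2}$. In a resonant channel it is a Yukawa kernel of mass comparable to $\varepsilon$, convolved with a Schwartz function. In both cases the kernel and its derivatives are $O(\varepsilon^{-2})$ in $L^1(\langle\varepsilon x\rangle^4dx)$.

Fix $n\ge3$ and put
$$
y(x)=\varepsilon^{-2}\sum_{|\alpha|\le n}\|\partial_x^\alpha U_a^{\rm mass}(\cdot,x)\|_{H^n_t}.
$$
Define $y_1(x)$ in the same way with all fields included. By observation (1), the nonlinearities are bounded by $C\varepsilon^4y_1(x)y(x)$ in $H^{n-2}_t$. Consequently
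$$
y\le\mathsf k*(y_1y)+\gamma,\qquad\mathsf k\ge0,\qquad\int\mathsf k\,\langle\varepsilon x\rangle^4dx\lesssim1 .
$$
By (4.2), $y_1$ is bounded. It is as small as we wish for $|\varepsilon x|\ge L$, if $L$ is large and $\varepsilon$ is small. The weight $\varpi=\langle\varepsilon x\rangle^{-4}+\gamma$ satisfies $\varpi(x-x')\lesssim\langle\varepsilon x'\rangle^4\varpi(x)$. Therefore
$$
\sup(y/\varpi)\le C_L+\tfrac12\sup(y/\varpi),
$$
which proves the first claim. The channel $(h,0)$ is nonresonant, so the same representation gives the bound for $\overline{h_a}$.

**The photon.** Now $|\partial^\alpha J|\lesssim\varepsilon^4\langle\varepsilon x\rangle^{-8}+\gamma$, and $\partial^\alpha J$ is bounded in $L^1$. Let $J^\flat$ be $J$ smoothly cut off at radius $e^{c_1/\varepsilon}$, with $c_1>0$ small. Then:

- $|\partial^\alpha J^\flat|\lesssim\varepsilon^4\langle\varepsilon x\rangle^{-8}$;
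- $J-J^\flat$ and its derivatives are $O(\gamma)$ in $L^\infty$ and bounded in $L^1$;
- $\int\langle x\rangle|\partial\cdot J^\flat|\,dx=O(\gamma)$, by (4.3), and likewise for derivatives.

Since $J_0$ is odd in $t$, the last bound gives $\int J_0^\flat\,dx=O(\gamma)$. It also gives $\int\overline{J_j^\flat}\,dx=-\int x_j\operatorname{div}\overline{J^\flat}\,dx=O(\gamma)$.

We have $A_0=\Delta^{-1}J_0$, and $\overline{A_j}=(\Delta^{-1}\mathbf P\overline J)_j+O(\gamma)$ by (4.3). Both kernels are homogeneous of degree $-1$ and smooth away from the origin. The contribution of $J-J^\flat$ is $O(\gamma)$. That of $J^\flat$, whose integral is $O(\gamma)$, is $O(\varepsilon^2\langle\varepsilon x\rangle^{-2}+\gamma)$. Derivatives are treated in the same way.

Finally, the nonzero harmonics of $A_j$ are recovered from $\Box A_j=J_j-\partial_j\partial_tA_0+O(\gamma)$ by Schwartz kernels. ∎

### 4.3 Proof of Theorem 2.2

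Part (i) follows from Proposition 3.3(i) and (4.2). Part (ii) was shown in Section 4.1, and part (iii) is Lemma 4.2. ∎

## 5 Stability of approximate solutions

### 5.1 Reduction to Floquet solutions

Fix a constant $\eta_0\ge1$ with $e^{\eta_0T}>\|\mathsf S\|$. Let
$$
\lambda=e^{-i\sigma T},\qquad|\operatorname{Re}\sigma|\le\omega/2,\qquad0<\eta:=\operatorname{Im}\sigma\le\eta_0 .
$$
For $X$ in the complexification of $\mathcal X$, put
$$
f=\|(\mathsf S-\lambda)X\|_{\mathcal X}+\gamma\|X\|_{\mathcal X}.
$$
The letter $\mathsf K$ denotes a quantity $(\varepsilon\eta)^{-C}$. Our aim is to prove
$$
\|X\|_{\mathcal X}\le\mathsf Kf. \tag{5.1}
$$

For a perturbation $w$ of all the fields, let $|w(t)|$ be its norm in $\mathcal Z$ plus $\|A_j\|_{L^2}+\|\nabla\partial_tA_0\|_{H^2}$. Let $\|w\|$ be the $L^2(0,T)$ norm of $|w(t)|$.

Let $w_X$ be the derivative of the solution at $U^*$ in the direction $X$. It solves the linearizations at $U^*$ of (2.4), of the Gauss laws and of the Lagrange equations. It therefore solves the linearizations at $U_a$ with errors $O(\gamma\|X\|_{\mathcal X})$.

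The function $w^\sharp(t)=\lambda w_X(t-T)-w_X(t)$ has data of size $O(f)$ at $t=T$. Hence $|w^\sharp(t)|\lesssim f$ on $[0,T]$. Take a smooth $\vartheta$ equal to $0$ near $t=0$ and to $1$ near $t=T$. The function $w=w_X+\vartheta w^\sharp$ extends to $\mathbb R$ with $w(t+T)=\lambda w(t)$. It solves all the equations linearized at $U_a$ with errors $O(f)$, and
$$
\|w\|\lesssim\|X\|_{\mathcal X}\lesssim\|w\|+f. \tag{5.2}
$$
In particular, a term $\gamma\|w\|$ can always be absorbed in $f$.

Write the $q$-components of $w$ as $e^{-i\sigma t}u$. Then $u$ lies in the space $\mathcal H$ of $T$-periodic $H^1_{t,x}$ functions with divergence-free photon component. Test the linearized Lagrange equations against $e^{-i\bar\sigma t}\tilde u$. We obtain
$$
P(\sigma)(u,\tilde u)=O(f)\|\tilde u\|_{\mathcal H},\qquad P(\sigma)=P_0+\sigma P_1-\sigma^2P_2. \tag{5.3}
$$
The forms $P_j$ are Hermitian, $P_0=\mathcal A''_\omega(q)$, and $P_2$ is the average of $\mathsf T_{vv}$. Let $P^0(\sigma)$ and $P_j^0$ be the same forms at $U=0$. They are diagonal, and $P^0(\sigma)$ has symbol $\mu(m^2+|\xi|^2-(\sigma+k\omega)^2)$.

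**Lemma 5.1.** *The forms $P_j-P_j^0$ are $O(\varepsilon)$ on $\mathcal H$. The linearization of $b(q,v)$ at $U_a$ is bounded from $L^2\times L^2$ to $\mathcal B$. These bounds persist after conjugation by $e^{\zeta(D)/\varepsilon}$, for any bounded $\zeta$ with Lipschitz constant at most $\nu$. In particular, these operators are $O(\gamma)$ between frequency sets at distance at least $\delta/4$.*

*Proof.* For $\mathsf V$ the bound follows from (4.1). In the direction $(u,\dot u)$, the second order term of $\mathsf T$ is
$$
2\|\dot u^h\|^2+\tfrac12\min_{b'}\Big\{\|\tilde{\dot u}-\Gamma(u)b_a-\mathsf D_qb'\|^2-2\langle\mathfrak e,\Gamma(u)b'\rangle\Big\}.
$$
The minimizer $b'$ is the linearization of $b$. By (2.1) and (4.1),
$$
\|\mathsf D_q-\mathsf D\|\lesssim\varepsilon,\qquad\|\Gamma(u)b_a\|_{L^2}+\|\Gamma(u)^*\mathfrak e\|_{\mathcal B}\lesssim\varepsilon\|u\|_{L^2}.
$$
This gives the first two claims.

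Since $\zeta(\xi)-\zeta(\xi')\le\nu|\xi-\xi'|$, conjugation at worst replaces each background factor by its weighted majorant. These also satisfy (4.1). For the last claim, take for $\zeta$ the truncated distance to one of the two sets, multiplied by $\nu$. ∎

### 5.2 Low frequencies

**Proposition 5.2.** *If $|\sigma|\le\sigma_0$, then $\|\Pi u\|_{\mathcal H}\le\mathsf Kf$.*

*Proof.* **Step 1: removing the high frequencies.** Let $\mathcal O=\{\delta/2\le|\xi|\le3\delta/2\}$. By (2.7), $P^0(\sigma)$ has a bounded inverse on $\mathcal O$. By Lemma 5.1 so does the restriction $P_{\mathcal O}$ of $P(\sigma)$. The same is true after conjugation with $\zeta=\nu\operatorname{dist}(\xi,\mathcal O^c)$. From (5.3),
$$
1_{\mathcal O}u=O(f)-P_{\mathcal O}^{-1}1_{\mathcal O}(P-P^0)1_{\mathcal O^c}u .
$$
On $\delta\le|\xi|\le5\delta/4$ we have $\zeta\ge\nu\delta/4$, so the last term is $O(\gamma\|u\|_{\mathcal H})$ there. Thus $u=O(f)$ on this smaller annulus.

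By Lemma 5.1, the frequencies $|\xi|>5\delta/4$ contribute $O(\gamma\|u\|_{\mathcal H})$ to the equation on $|\xi|\le\delta$. So (5.3) holds for $\Pi u$ and all $\tilde u=\Pi\tilde u$. For the rest of the proof we write $u$ for $\Pi u$ and $\|\cdot\|$ for the norm of $\mathcal H$.

**Step 2: the nonresonant part.** Let $u_r$ be the nonresonant part of $u$. By (2.7) and Lemma 5.1,
$$
\|u_r\|\lesssim\varepsilon\|u\|+f,\qquad\text{hence}\qquad\|u\|\lesssim\|u\|_{L^2}+f. \tag{5.4}
$$
The forms $P_j^0$ are diagonal, so $(P_1u)_r$ and $(P_2u)_r$ are $O(\varepsilon\|u\|+f)$. The equation now gives
$$
\|(P_0u)_r\|\lesssim\varepsilon|\sigma|\|u\|+f. \tag{5.5}
$$

**Step 3: the time translation mode.** Let $z=\partial_tq_a$, so that $\|z\|\lesssim\varepsilon^{1/2}$. Differentiating Proposition 3.3(ii) in time gives $P_0(u,z)=O(\gamma\|u\|)$.

Since $\mathsf T$ is quadratic in $v$, we have $\mathsf T_{qv}(u,z)=2\mathsf T_qu$ and $\mathsf T_{vv}(\cdot,z)=\mathsf T_v$ along $q_a$. Collecting the terms linear in $\sigma$ and integrating by parts in $t$, we get
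$$
P_1(u,z)=-i\,\overline{\Big(\mathsf T_{qv}(u,z)+\mathsf T_{vv}(\partial_tu,z)-(\tfrac d{dt}\mathsf T_v)u\Big)}=-2i\omega^2\,\mathcal T'u,
$$
where the bar is the time average. Testing (5.3) against $z$ therefore yields
$$
|\mathcal T'u|\lesssim\varepsilon^{1/2}|\sigma|\|u\|+\mathsf Kf. \tag{5.6}
$$

**Step 4: positivity.** The coefficient of $\mathcal T'\otimes\mathcal T'$ in (3.3) is $O(\varepsilon)$, and $\|\mathcal T'\|_{\mathcal H^*}\lesssim\varepsilon^{1/2}$. By (5.5) and (5.6),
$$
\|(\mathcal F''u)_r\|\lesssim\varepsilon|\sigma|\|u\|+\mathsf Kf .
$$
The inequality (3.4) extends to complex $u$. Together with (3.3) and (5.6), it gives
$$
P_0(u,u)\ge-C\varepsilon^2|\sigma|^2\|u\|^2-\mathsf Kf^2 .
$$
Because the $P_j$ are Hermitian,
$$
\operatorname{Im}\big(\bar\sigma P(\sigma)(u,u)\big)=-\eta\big(P_0(u,u)+|\sigma|^2P_2(u,u)\big).
$$
On $|\xi|\le\delta$ we have $P_2(u,u)\ge c\|u\|_{L^2}^2-C\varepsilon\|u\|^2$. Using (5.3) and (5.4), we conclude that
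$$
|\sigma|^2\|u\|^2\le\mathsf Kf\|u\|+\mathsf Kf^2 .
$$
Since $|\sigma|\ge\eta$, the proposition follows. ∎

### 5.3 The remaining frequencies

We now use the linearization of (2.4). Let $\mathcal R(z)=(-\Delta-z)^{-1}$ on $\mathbb R^3$. For $z\notin(0,\infty)$,
$$
\|\langle x\rangle^{-1}\nabla\mathcal R(z)\langle x\rangle^{-1}\|_{L^2\to L^2}+\langle z\rangle^{1/2}\|\langle x\rangle^{-1}\mathcal R(z)\langle x\rangle^{-1}\|_{L^2\to L^2}\le C .
$$
For $|z|\ge1$ this is Agmon's estimate [1]. For $|z|\le1$ the two kernels are $O(|x-y|^{-2}+|x-y|^{-1})$, and Hardy's inequality applies. Rescaling gives
$$
\|\langle\varepsilon x\rangle^{-1}\nabla\mathcal R(z)\langle\varepsilon x\rangle^{-1}\|\lesssim\varepsilon^{-1},\qquad\|\langle\varepsilon x\rangle^{-1}\mathcal R(z)\langle\varepsilon x\rangle^{-1}\|\lesssim\min(\varepsilon^{-2},\varepsilon^{-1}|z|^{-1/2}). \tag{5.7}
$$
Also $\mathbf P$ is bounded on $L^2(\langle\varepsilon x\rangle^2dx)$ uniformly in $\varepsilon$, since this is an $A_2$ weight [19].

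Let $\|w\|_{\rm loc}$ be the $L^2((0,T)\times\mathbb R^3)$ norm of $\langle\varepsilon x\rangle^{-1}\partial_x^\alpha(w,\partial w)$, where $|\alpha|\le3$ for $h$ and $|\alpha|\le2$ for the other fields. For source terms, let $\|g\|_{\rm src}$ be the norm of $\langle\varepsilon x\rangle\partial_x^\alpha g$ with the same ranges of $\alpha$. Hardy's inequality gives $\|w\|_{\rm loc}\lesssim\varepsilon^{-1}\|w\|$.

In the linearizations of $N^h$, $N^i$ and $J$, cut off the coefficients at radius $e^{c_1/\varepsilon}$, with $c_1$ small. Denote the resulting source by $g$. By (2.5),
$$
\|g\|_{\rm src}\lesssim\varepsilon^2\|w\|_{\rm loc}. \tag{5.8}
$$
The discarded coefficients are $O(\gamma)$ in $W^{3,\infty}$. Those that multiply the perturbation of $A_0$ or $\partial_tA_0$ contain a massive factor. They are bounded in $H^3$, and hence are $O(\gamma)$ in $W^{3,3}$. So the discarded terms are $O(\gamma\|w\|)$, and we include them among the errors $O(f)$.

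Expand $w$ in the harmonics $e^{-i\tau t}$, $\tau=\sigma+k\omega$. Since $\operatorname{Im}\tau=\eta$, we have
$$
\frac{1+|\tau|+|\xi|}{|m^2+|\xi|^2-\tau^2|}\lesssim\eta^{-2},\qquad|\tau|^{-1}\le\eta^{-1}.
$$
Thus the errors contribute at most $\mathsf Kf$ to either norm of $w$, and
$$
\|w\|\le\mathsf K(\|w\|_{\rm loc}+f). \tag{5.9}
$$

Call a channel *regular* if $|\tau^2-m^2|\ge c_0\langle\tau\rangle^2$, where $c_0>0$ is a small fixed constant and $m=0$ for $A_\nu$. Let $w_{\rm reg}$ be the sum of the regular channels. We apply (5.7) with $z=\tau^2-m^2$. For $A_0$ we use the last equation of (2.4) and (5.7) with $z=0$. By Plancherel's theorem in time and (5.8),
$$
\|w_{\rm reg}\|_{\rm loc}\lesssim\varepsilon^{-1}\|g\|_{\rm src}+\mathsf Kf\lesssim\varepsilon\|w\|_{\rm loc}+\mathsf Kf. \tag{5.10}
$$

**Proposition 5.3.** *For every $\sigma$ as in Section 5.1, $\|w\|_{\rm loc}\le\mathsf Kf$.*

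*Proof.* **The case $|\sigma|\ge\sigma_0$.** Then $\tau$ has distance at least $\sigma_0$ from $\omega\mathbb Z$. The masses $0,1,2$ lie within $O(\varepsilon^2)$ of $\omega\mathbb Z$, so all their channels are regular.

If $M>1$, the number $2M$ is not an integer, by (1.2). Hence at most one harmonic of $Z$ fails to be regular. Call it $w_{\rm exc}$.

The part of $g$ that maps $w_{\rm exc}$ to its own channel involves only time averages of the coefficients. By observation (1), these averages are linear in $\overline{h_a}$ and its derivatives, plus terms at least quadratic in $U_a$. By (2.5) they are $O(\varepsilon^4\langle\varepsilon x\rangle^{-2})$. The bound $\varepsilon^{-2}$ in (5.7) then gives
$$
\|w_{\rm exc}\|_{\rm loc}\lesssim\|w_{\rm reg}\|_{\rm loc}+\varepsilon^2\|w_{\rm exc}\|_{\rm loc}+\mathsf Kf .
$$
Together with (5.10), this proves the claim.

**The case $|\sigma|\le\sigma_0$.** By (2.7), all nonresonant channels are regular. Let $w_{\rm res}$ be the sum of the resonant ones, including their time components. Put $\chi_0(\xi)=\chi(4\xi)$.

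By (2.7), $(1-\chi_0)/(|\xi|^2+m^2-\tau^2)$ is a symbol of order $-2$. It is therefore uniformly bounded on the weighted spaces. For the channel $(A_0,0)$ we use the linearized Gauss law and the symbol $(1-\chi_0)/|\xi|^2$. Hence
$$
\|(1-\chi_0(D))w_{\rm res}\|_{\rm loc}\lesssim\varepsilon^2\|w\|_{\rm loc}+\mathsf Kf .
$$
The function $\chi_0(D)w_{\rm res}$ has finitely many harmonics and frequencies $|\xi|\le\delta/2$. Its $q$-components are bounded by $\|\Pi u\|_{\mathcal H}$. By Lemma 5.1, its time components are bounded in $\mathcal B$ by $C(\|\Pi u\|_{\mathcal H}+f)$. Proposition 5.2 now gives $\|\chi_0(D)w_{\rm res}\|_{\rm loc}\le\mathsf Kf$. Adding (5.10) and absorbing the small terms finishes the proof. ∎

### 5.4 Proof of Theorem 2.3

Proposition 5.3, (5.9) and (5.2) give (5.1). If $\eta\ge e^{-c/\varepsilon}$ with $c$ small, then $\mathsf K\gamma\le\frac12$. So
$$
\|X\|_{\mathcal X}\le(\varepsilon\eta)^{-C}\|(\mathsf S-\lambda)X\|_{\mathcal X}\qquad\text{for }|\lambda|=e^{\eta T},\quad e^{-c/\varepsilon}\le\eta\le\eta_0 .
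$$
A spectral point of maximal modulus is an approximate eigenvalue. Therefore the spectral radius of $\mathsf S$ is less than $\exp(Te^{-c/\varepsilon})$, and the last inequality bounds the resolvent. After decreasing $c$, this gives the assertion on the spectrum.

For $1\le n\le e^{c/\varepsilon}$, take $\eta=1/n$ in
$$
\mathsf S^n=\frac1{2\pi i}\oint_{|\lambda|=e^{\eta T}}\lambda^n(\lambda-\mathsf S)^{-1}d\lambda .
$$
Since $|\lambda|^n=e^T$, we obtain $\|\mathsf S^n\|\le(n/\varepsilon)^C$. ∎

## 6 Error estimates over exponentially long time

Time reflection preserves the equations and fixes $X_a$. It is therefore enough to consider $t\ge0$. Let $C_2$ be the exponent in Theorem 2.3, and put $\mathsf K_n=(n/\varepsilon)^{C_2}$. All norms in this section are those of $\mathcal X$.

*Proof of Theorem 1.1.* Let $U_\varepsilon$ be the solution with data $X_a$, and put $Y_j=\Phi^j(X_a)-X_a$. By (2.6) and the discrete Duhamel formula,
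$$
\max_{j\le n}\|Y_j\|\le Cn\mathsf K_n\Big(\gamma+\max_{j<n}\|Y_j\|^2\Big).
$$
For $n\le e^{c/\varepsilon}$ with $c$ small enough, induction shows that all the $Y_j$ are defined and exponentially small.

Proposition 2.1 extends this bound to intermediate times and to the time components. Thus $U_\varepsilon$ stays exponentially close to the periodic field $U_a$, which proves (ii). Part (i) then follows from Theorem 2.2(i). ∎

*Proof of Theorem 1.2.* Put $D_j=\Phi^j(X(0))-\Phi^j(X_a)$. The second derivative of $\Phi$ is bounded, so
$$
D_{j+1}=\mathsf SD_j+O\big((\|Y_j\|+\|D_j\|)\|D_j\|\big).
$$
For $1\le n\le T_*$ this gives
$$
\max_{j\le n}\|D_j\|\le\mathsf K_nd+Cn\mathsf K_n\Big(\gamma+\max_{j<n}\|D_j\|\Big)\max_{j<n}\|D_j\| .
$$
Take $\kappa=C_2+2$, and decrease $c$ so that $n\mathsf K_n\gamma=o(1)$. The hypothesis on $d$ gives $n\mathsf K_n^2d\le\varepsilon^4$. By induction, the solution exists and $\|D_j\|\le2\mathsf K_nd$ for $j\le n$. Applying Proposition 2.1 on each period yields (1.6). ∎
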